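\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}

\newcommand{\PC}{\mathcal{PC}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}

\title{Beating Greedy Is as Hard as Beating Exhaustive Search:\\ Karp's Problem and the Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest clique of $G(n,\frac12)$ has about $2\log_2 n$ vertices, and the greedy algorithm finds about $\log_2 n$. Karp asked in 1976 whether a clique of size $(1+\eps)\log_2 n$ can be found in polynomial time. The known evidence that it cannot, including the Overlap Gap Property, concerns restricted classes of algorithms. We give a reduction that applies to all algorithms. Any algorithm that finds such a clique in time $T$ can be used to find a maximum clique, and to recover a planted clique of any size $k\ge 3\log_2 n$, in time $T\cdot n^{(1/2-\eps^2/2+o(1))\log_2 n}$. Exhaustive search, the fastest known method when $k=O(\log n)$, takes time $n^{(1/2+o(1))\log_2 n}$.

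Hence Karp's conjecture holds for every $\eps>0$ if exhaustive search is optimal for the planted clique problem, even just among polynomial-space algorithms. The reduction is tight: the optimality of exhaustive search is \emph{equivalent} to Karp's problem having complexity $n^{(\eps^2/2+o(1))\log_2 n}$. We obtain the same factor-two threshold for independent sets at all edge densities, and lower bounds for dense subgraphs of logarithmic size. Our main tool is an unconditional theorem: any algorithm that finds one clique of a given size in a random graph can be made to find every clique of that size, each with nearly its uniform share of probability.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the problem of finding a large clique in the Erd\H{o}s--R\'enyi graph $G(n,\frac12)$. With high probability (w.h.p.) the largest clique has $(2+o(1))\log n$ vertices, where $\log$ is to base two. The greedy algorithm finds $(1+o(1))\log n$ vertices \cite{GM75}. Karp \cite{Kar76} asked whether a polynomial-time algorithm can reach $(1+\eps)\log n$ for some fixed $\eps>0$. Fifty years later none is known, and the assertion that none exists is called \emph{Karp's conjecture}. The same factor of two separates existence from efficient search for independent sets and colorings of sparse random graphs.

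The planted clique model $G(n,\frac12,k)$ grew out of this question \cite{Jer92}. One picks a uniformly random set $\PC$ of $k$ vertices in $G(n,\frac12)$ and adds all edges inside it. The task is to recover $\PC$. This is possible once $k\ge(2+c)\log n$ for a constant $c>0$, but polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$ \cite{AKS98,KM26}. For $k=O(\log n)$, the best known running time is that of exhaustive search, which visits every clique of the graph and takes time $n^{(1/2+o(1))\log n}$. The same is true for finding a maximum clique in the unplanted graph; see \cite{LPPV26} for a recent account.

\paragraph{Two kinds of evidence.}
In their study of the planted clique landscape, Gamarnik and Zadik \cite{GZ19} contrast two ways of explaining such computational gaps.

\begin{itemize}
\item[(1)] \textbf{Reductions.} Assuming that planted cliques are hard to find, one obtains lower bounds against all efficient algorithms for sparse PCA, submatrix detection and many other problems \cite{BR13,BBH18}. These are problems with a hidden signal. Karp's problem has none: it has superpolynomially many solutions, and the algorithm may return any of them. The known link between the two problems, due to Juels and Peinado \cite{JP00}, goes the other way. It deduces from Karp's conjecture that small planted cliques are hard to find.

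\item[(2)] \textbf{Geometry of the solution space.} Above the greedy size the solutions shatter \cite{COE15} and exhibit the Overlap Gap Property (OGP). In sparse graphs this rules out local algorithms \cite{GS17,RV17} and low-degree polynomials \cite{GJW20,Wei22}. Lower bounds are also known for online algorithms \cite{GKW25} and for the Metropolis process \cite{Jer92,CMZ23}. Each of these results is confined to a class of algorithms. Some restriction is unavoidable, because certain easy problems have the OGP too \cite{LS24}.
\end{itemize}

So the second approach predicts the threshold $\log n$, while the first is the one that can address arbitrary algorithms. We know of no earlier reduction that yields this threshold from an assumption about another problem.

\subsection*{Contribution and Discussion}

We give such a reduction. Its starting point is the first moment curve. The expected number of cliques of size $x\log n$ is
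\[
n^{(x-x^2/2+o(1))\log n}.
\]
The exponent peaks at $x=1$, where it equals $\frac12$. The greedy algorithm stops at this peak, and exhaustive search spends its time crossing it. At $x=1+\eps$ the exponent is only $(1-\eps^2)/2$. An algorithm that lands beyond the peak would therefore let us skip it, \emph{provided that we could force the algorithm to land on every clique of that size}.

\paragraph{Finding one clique means finding all of them.}
Nothing in the specification of an algorithm forces this. It could be deterministic, or return only cliques with some rare property. Theorem~\ref{thm:cover} shows that a simple modification removes every such preference. We keep a small random fraction of the vertices, replace the rest of the graph by fresh randomness, and run the algorithm on the result. Then w.h.p.\ \emph{every} clique of the target size in the original graph is returned with nearly its uniform share of probability. In particular, search is as hard as uniform sampling, up to a factor $n^{O(\log\log n)}$ in the running time (Corollary~\ref{cor:sample}). For cliques, then, an algorithm gains little by aiming at atypical solutions.

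\paragraph{Karp's conjecture.}
It follows that beating the greedy algorithm by any constant factor improves the exponent of exhaustive search for planted clique (Theorem~\ref{thm:planted}). So Karp's conjecture is implied by the following statement.

\begin{hypothesis}\label{hyp}
There is no $c>0$ for which a randomized algorithm with running time $n^{(1/2-c)\log n}$ and polynomial space recovers $\PC$ w.h.p.\ in $G(n,\frac12,\lceil 3\log n\rceil)$.
\end{hypothesis}

Weaker assumptions give weaker thresholds. If recovery needs time $n^{\Omega(\log n)}$, as in the strong planted clique hypothesis of \cite{MRS21}, then cliques of size $(2-c)\log n$ are hard to find for some $c>0$. The standard planted clique conjecture already excludes coming within an additive constant of the maximum (Corollary~\ref{cor:karp}).

\paragraph{How strong is the hypothesis?}
Hypothesis~\ref{hyp} prescribes an exact exponent, which the standard conjecture does not. We do not derive Karp's conjecture from the standard conjecture, and exact-exponent hypotheses do sometimes fail \cite{Fis26}. Three facts speak for this one. First, it is necessary for the sharp conclusion: it is equivalent to the natural algorithm for Karp's problem having the optimal exponent (Theorem~\ref{thm:equiv}). Second, our reduction consists of independent trials. It therefore suffices to assume that no \emph{polynomial-time} algorithm outputs $\PC$ with probability $n^{-(1/2-c)\log n}$ on most inputs. This is the kind of success-probability bound studied in \cite{PP10}. Third, for cliques of constant size, the analogous exponent is a proven lower bound for bounded-depth circuits \cite{Ros08}.

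\paragraph{Sparse graphs and dense subgraphs.}
The reduction works for independent sets in $G(n,p)$ for all $p\le\frac12$ with $np$ large, including constant average degree (Theorem~\ref{thm:sparse}). It also applies to the densest $K$-subgraph problem of \cite{BBSV19,GZ19,EG22} when $K=\Theta(\log n)$. There the first moment curve itself gives a lower bound on the running time (Theorem~\ref{thm:dense}).

\paragraph{Closest earlier work.}
The comparison of planted and unplanted graphs goes back to \cite{JP00}. Using a solver for instances with many solutions to solve instances with few, by repeated rerandomization, is the strategy of Dinur, Keller and Klein \cite{DKK21} for $k$-SUM. The vertex resampling operation combines the embedding and shrinking reductions of Hirahara and Shimizu \cite{HS23,HS24}, and it was used in the present form by Nagda and Raghavendra \cite{NR25}. These last three papers amplify inverse-polynomial advantages for the planted problem. We need to control events of probability $n^{-\Theta(\log n)}$, or $e^{-\Theta(n)}$ in sparse graphs, with almost no loss in the exponent. For this we prove a reverse hypercontractive inequality for vertex resampling. Inequalities of this type are due to Borell \cite{Bor82}, and to Mossel, Oleszkiewicz and Sen \cite{MOS13} for general product spaces.

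\paragraph{Notations.}
We write $\log$ for the binary logarithm, $\ln$ for the natural logarithm, and $\omega(G)$ for the clique number. The expected number of $q$-cliques in $G(n,p)$ is
\[
Z_q=\binom nq p^{\binom q2}.
\]
When $p$ is not mentioned it equals $\frac12$. For a positive function $f$ on a finite probability space and $s\neq0$, we put $\|f\|_s=(\E f^s)^{1/s}$.

\section{Main Results}

\subsection{Finders and exponents}

Algorithms are randomized and may toss coins of any bias. They are given the parameters of the problem.

\begin{definition}[Finder]
A \emph{$q$-clique finder} is an algorithm $\A$ that returns either a $q$-clique of its input or the symbol $\bot$. Its \emph{success probability} on $G(n,p)$ is $\delta=\PP[\A(G)\neq\bot]$, taken over the graph and the coins of $\A$.
\end{definition}

We always assume that a finder first relabels the vertices by a uniformly random permutation, and undoes the relabeling at the end. This does not change $\delta$. An algorithm that finds larger cliques becomes a $q$-clique finder by discarding vertices.

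\begin{definition}[Exponents]
The \emph{exponent} of a task is the infimum of all $\alpha>0$ such that some algorithm with running time $n^{\alpha\log n}$ solves the task with probability bounded away from zero as $n\to\infty$. For $\eps\in(0,1)$ and $C>2$:
\begin{itemize}
\item $\kappa(\eps)$ is the exponent of finding a clique of size $\lceil(1+\eps)\log n\rceil$ in $G(n,\frac12)$;
\item $\mu$ is the exponent of finding a maximum clique in $G(n,\frac12)$;
\item $\sigma(C)$ is the exponent of recovering $\PC$ in $G(n,\frac12,\lceil C\log n\rceil)$.
\end{itemize}
\end{definition}

One may allow all algorithms in this definition, or only those using polynomial space. Our reductions add only polynomial space, so every statement about exponents holds under either convention.

\subsection{Every clique is found}

\begin{definition}[Resampled finder]
Let $\A$ be a $q$-clique finder for $G(n,p)$ and let $\rho\in(0,1)$. On input $G$, the algorithm $\A_\rho$ does the following.
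\begin{enumerate}
\item Form a set $U$ by including each vertex independently with probability $\rho$.
\item Form a graph $G'$ that agrees with $G$ on pairs inside $U$. Every other pair is an edge of $G'$ independently with probability $p$.
\item If $\A(G')$ is a clique contained in $U$, return it. Otherwise return $\bot$.
\end{enumerate}
\end{definition}

Every clique returned by $\A_\rho$ is a clique of $G$. For $\eta\in(0,\frac12]$ and $\delta>0$ set
\begin{equation}\label{eq:pi}
\pi=n^{-3\eta}\left(\frac{\delta}{Z_q}\right)^{1+3\eta}.
\end{equation}

\begin{theorem}[Every clique is found]\label{thm:cover}
Let $p\in(0,1)$, $1\le q\le n$, $\eta\in(0,\frac12]$ and $0<\rho\le(\eta/2)^4$. Let $\A$ be a $q$-clique finder with success probability $\delta>0$ on $G(n,p)$. Then with probability at least $1-1/n$ over $G\sim G(n,p)$,
\[
\PP\left[\A_\rho(G)=Q\mid G\right]\ge\rho^q\pi\qquad\text{for every $q$-clique $Q$ of $G$.}
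\]
\end{theorem}

The theorem makes no assumption on how $\A$ works or how small $\delta$ is.

\begin{corollary}[Search implies sampling]\label{cor:sample}
Let $p=\frac12$, let $q\le(2-c)\log n$ for a constant $c>0$, and let $\delta\ge n^{-O(\log n)}$. Take $\eta=(\log n)^{-3}$ and $\rho=(\eta/2)^4$. Then w.h.p.\ over $G$, the algorithm $\A_\rho$ returns a clique with probability at least $\delta n^{-O(\log\log n)}$. Conditioned on this, its output is within total variation distance $o(1)$ of a uniformly random $q$-clique of $G$.
\end{corollary}

Both statements are proved in Section~\ref{sec:cover}.

\subsection{From Karp's problem to the planted clique}

\begin{theorem}[Recovering a planted clique]\label{thm:planted}
Let $1\le q\le k\le n$ and $\eta\in(0,\frac12]$. Let $\A$ be a $q$-clique finder with success probability $\delta>0$ on $G(n,\frac12)$. There is an algorithm $\B$, which calls $\A$ once and otherwise runs in polynomial time, such that
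\begin{equation}\label{eq:planted}
\PP[\B(G)=\PC\mid G,\PC]\ge(\eta/4)^{4q}\,\pi
\end{equation}
with probability at least $1-2/n-2n2^{-q}$ over $G\sim G(n,\frac12,k)$.

In particular, fix $\eps\in(0,1)$ and $c>0$. Suppose that $q=\lceil(1+\eps)\log n\rceil$, that $\delta\ge n^{-O(\log n)}$, and that $\A$ runs in time $T$. Then for every $k\ge(2+c)\log n$, the planted clique can be recovered w.h.p.\ in time
\begin{equation}\label{eq:time}
\frac T\delta\cdot n^{\left(\frac12-\frac{\eps^2}{2}+o(1)\right)\log n},
\end{equation}
using the space of $\A$ and polynomial additional space.
\end{theorem}

\begin{corollary}\label{cor:karp}
Let $\eps\in(0,1)$ and $3\log n\le k=k(n)\le n$.
\begin{itemize}
\item[(1)] Assume Hypothesis~\ref{hyp}. Then Karp's conjecture holds. Moreover, for every constant $c<\eps^2/2$, no polynomial-time algorithm finds a clique of size $(1+\eps)\log n$ in $G(n,\frac12)$ with probability at least $n^{-c\log n}$ for all large $n$. The same holds for finding a proper coloring with at most $(1-\eps)n/\log n$ colors.
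\item[(2)] If recovering $\PC$ in $G(n,\frac12,k)$ has exponent at least $s>0$, then $\kappa(\eps)\ge s-(1-\eps^2)/2$. This is positive for all $\eps$ close enough to $1$.
\item[(3)] Suppose that no polynomial-time algorithm recovers $\PC$ w.h.p.\ in $G(n,\frac12,k)$. Then for every constant $D$, no polynomial-time algorithm finds a clique of size $\omega(G)-D$ in $G\sim G(n,\frac12)$ with probability at least $\frac12$ for all large $n$.
\end{itemize}
\end{corollary}

The proofs are in Section~\ref{sec:planted}.

\begin{remark}
The finder may be a quantum algorithm, since it is used only as a black box on classical inputs. Corollary~\ref{cor:karp}(1) thus extends to quantum finders, if the success-probability form of Hypothesis~\ref{hyp} is assumed for quantum polynomial time.
\end{remark}

\subsection{Independent sets at all densities}

For $0<p\le\frac12$ define
\[
d=np,\qquad b=\ln\frac1{1-p},\qquad r=\frac{\ln d}{b},\qquad\Lambda=r\ln d.
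\]
For large $d$, the greedy algorithm finds an independent set of size about $r$ in $G(n,p)$, and the largest one has size about $2r$. Exhaustive search visits $e^{(1/2+o(1))\Lambda}$ independent sets in expectation (see Lemma~\ref{lem:aux} for the upper bound). When $p=\frac12$ we have $r=\log n-1$ and $e^\Lambda=n^{(1+o(1))\log n}$. When $d$ is constant we have $r\sim n\ln d/d$ and $\Lambda\sim n\ln^2d/d$.

\begin{theorem}[All densities]\label{thm:sparse}
For all $\eps,\xi\in(0,1)$ there is $d_0$ such that the following holds whenever $p\le\frac12$ and $np\ge d_0$. Suppose that $\A$ finds an independent set of size at least $(1+\eps)r$ in $G(n,p)$ with probability $\delta$. Then there is an algorithm $\B$, which calls $\A$ once and otherwise runs in polynomial time, with this property. With probability at least $1-2/n$ over $G\sim G(n,p)$, every independent set $I$ of $G$ with $|I|\ge(1+\eps)r$ satisfies
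\[
\PP[\B(G)=I\mid G]\ge\delta^{1+\xi}\exp\left(-\left(\frac12-\frac{\eps^2}2+\xi\right)\Lambda\right).
\]
\end{theorem}

The proof is in Section~\ref{sec:sparse}. The theorem applies in particular to a maximum independent set. Suppose that for each $c>0$ and all large $d$, no polynomial-time algorithm outputs a maximum independent set of $G(n,d/n)$ with probability $e^{-(1/2-c)\Lambda}$ on most graphs. Then for each $\eps>0$ and all large $d$, no polynomial-time algorithm finds independent sets of size $(1+\eps)n\ln d/d$ w.h.p. This is exactly the threshold predicted by the OGP in \cite{RV17,Wei22}.

\subsection{The reduction is tight}

\begin{theorem}[Equivalence]\label{thm:equiv}
We have $\kappa(\eps)\le\eps^2/2$, $\mu\le\frac12$ and $\sigma(C)\le\frac12$ for all $\eps\in(0,1)$ and $C>2$. The following statements are equivalent.
\begin{itemize}
\item[(1)] $\sigma(C)=\frac12$ for some $C>2$.
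\item[(2)] $\sigma(C)=\frac12$ for every $C>2$.
\item[(3)] $\mu=\frac12$.
\item[(4)] $\kappa(\eps)=\eps^2/2$ for some $\eps\in(0,1)$.
\item[(5)] $\kappa(\eps)=\eps^2/2$ for every $\eps\in(0,1)$.
\end{itemize}
Under the polynomial-space convention, they are also equivalent to Hypothesis~\ref{hyp}.
\end{theorem}

So improving the exponent for any one of these problems improves it for all of them. The proof is in Section~\ref{sec:equiv}.

\subsection{Dense subgraphs}

Let $h$ be the binary entropy in bits. For $x>1$ and $\gamma\in(\frac12,1]$ put
\[
z(x,\gamma)=x-\frac{x^2}2\left(1-h(\gamma)\right).
\]
For $K=\lceil x\log n\rceil$, this is the first moment exponent of the $K$-sets that span at least $\gamma\binom K2$ edges. Such sets exist w.h.p.\ when $z(x,\gamma)>0$ \cite{BBSV19}.

\begin{theorem}[Dense subgraphs]\label{thm:dense}
Suppose that an algorithm finds such a $K$-set in $G(n,\frac12)$ in time $T$, with probability bounded away from zero. Then for every $k\ge\max\{K,3\log n\}$, the planted clique in $G(n,\frac12,k)$ can be recovered w.h.p.\ in time $T\cdot n^{(z(x,\gamma)+o(1))\log n}$. Under Hypothesis~\ref{hyp}, no polynomial-time algorithm of this kind exists when $z(x,\gamma)<\frac12$.
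\end{theorem}

The proof is in Section~\ref{sec:dense}. For every $x>1$ we have $z(x,\gamma)<\frac12$ when $\gamma$ is close enough to $1$. So the threshold in Karp's problem is stable under allowing a small fraction of missing edges.

\section{Proof of Theorem \ref{thm:cover}}\label{sec:cover}

\subsection{Roadmap}

Fix a $q$-set $Q$ and condition on its being a clique. The probability that $\A$ returns $Q$ is then a function $f$ of the remaining pairs, with mean $\delta/Z_q$. This function may vanish on almost all graphs. Resampling replaces $f$ by an average $\mathcal Tf$, and we need $\mathcal Tf$ to be nearly as large as its mean on almost every graph. We get this by bounding a negative moment of $\mathcal Tf$.

Lemma~\ref{lem:one} treats a single vertex, and Lemma~\ref{lem:all} treats all vertices together. The operators of two different vertices share a coordinate, so $\mathcal T$ is not a product operator. The usual tensorization argument needs one extra step to handle this.

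\subsection{A reverse hypercontractive inequality}

Throughout this subsection $\eta\in(0,\frac12]$, $M=1/\eta$ and $a=1-\eta$. The first lemma is a special case of the results of \cite{MOS13}. We include a direct proof.

\begin{lemma}\label{lem:one}
If $0\le\rho\le(\eta/2)^4$, then every positive function $f$ on a finite probability space satisfies
\[
\|\rho f+(1-\rho)\E f\|_{-M}\ge\|f\|_a .
\]
\end{lemma}

\begin{proof}
By homogeneity assume $f=1+u$, with $u>-1$ and $\E u=0$. For $t>-1$ define
\[
\phi(t)=\frac{(1+\rho t)^{-M}-1}{M}+\rho t,\qquad\psi(t)=t-\frac{(1+t)^a-1}{a}.
\]
Both functions vanish at $0$, together with their first derivatives. Their second derivatives are
\[
\phi''(t)=(M+1)\rho^2(1+\rho t)^{-M-2},\qquad\psi''(t)=\eta(1+t)^{-1-\eta}.
\]
We claim that $\phi''\le\psi''$. Note that $M+2\le2/\eta$. If $t\ge0$, then $1+\rho t\ge\max\{1,\rho(1+t)\}$. Since $\rho^{1-\eta}\le\rho^{1/2}\le\eta^2/4$, we get
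\[
\phi''(t)\le\frac2\eta\rho^2(1+\rho t)^{-1-\eta}\le\frac2\eta\rho^{1-\eta}(1+t)^{-1-\eta}\le\psi''(t).
\]
If $-1<t<0$, then $(1+\rho t)^{M+2}\ge1-(M+2)\rho\ge\frac12$. Thus $\phi''(t)\le4\rho^2/\eta\le\eta\le\psi''(t)$. This proves the claim, and hence $\phi\le\psi$.

Let $m=\E\psi(u)$. Using $\E u=0$,
\[
\E(1+\rho u)^{-M}=1+M\,\E\phi(u)\le e^{Mm},\qquad\E(1+u)^a=1-am\le e^{-am}.
\]
Therefore $\|1+\rho u\|_{-M}\ge e^{-m}\ge\|1+u\|_a$.
\end{proof}

Now let $\mathcal E$ be a finite set of pairs of vertices. Let $(x_e)_{e\in\mathcal E}$ be independent random variables, each taking finitely many values. Let $W$ be a finite set of vertices that meets every pair in $\mathcal E$. For $v\in W$, let $\E_v$ denote averaging over all $x_e$ with $v\in e$. Given numbers $\rho_v\in[0,(\eta/2)^4]$, define
\[
\mathcal T_v=\rho_v\,\mathrm{Id}+(1-\rho_v)\E_v,\qquad\mathcal T=\prod_{v\in W}\mathcal T_v .
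\]
The operators $\mathcal T_v$ commute. The operator $\mathcal T$ discards each $v\in W$ independently with probability $1-\rho_v$, and averages over all coordinates that contain a discarded vertex.

\begin{lemma}\label{lem:all}
Every positive function $f$ of $(x_e)_{e\in\mathcal E}$ satisfies $\|\mathcal Tf\|_{-M}\ge\|f\|_a$. Consequently, if $f$ takes values in $[0,1]$ and $\E f>0$, then for all $\theta>0$,
\begin{equation}\label{eq:tail}
\PP[\mathcal Tf<\theta]\le\left(\frac{\theta}{(\E f)^{1/a}}\right)^{M}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|W|$. If $W$ is empty then so is $\mathcal E$, and there is nothing to prove. Otherwise fix $v\in W$. Let $X$ collect the coordinates whose pair contains $v$, and let $Y$ collect the others. Every pair indexing $Y$ meets $W'=W\setminus\{v\}$.

Let $D\subseteq W'$ be the random set of discarded vertices. Write $\E^X_D$ and $\E^Y_D$ for averaging over those coordinates of $X$ and of $Y$, respectively, that meet $D$. With $F=\mathcal T_vf$ we have
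\[
\mathcal Tf=\sum_D\PP[D]\,\E^Y_D\,\E^X_DF .
\]
Let $\mathcal T'=\sum_D\PP[D]\,\E^Y_D$. This is the operator of the lemma for the coordinates $Y$ and the vertex set $W'$.

For a positive function $g(X,Y)$, let $\nu(g)$ be its $(-M)$-norm in $X$, which is a function of $Y$. We use three facts.
\begin{itemize}
\item[(i)] By the reverse Minkowski inequality, the $(-M)$-norm of an average of positive functions is at least the average of their $(-M)$-norms.
\item[(ii)] $\nu(\E^X_Dg)\ge\nu(g)$. This is Jensen's inequality for the convex function $t\mapsto t^{-M}$.
\item[(iii)] $\nu(F)\ge f_a$, where $f_a(Y)$ is the $a$-norm of $f$ in $X$. This is Lemma~\ref{lem:one}, applied for each value of $Y$.
\end{itemize}
Applying these in order gives, pointwise in $Y$,
\[
\nu(\mathcal Tf)\ge\sum_D\PP[D]\,\E^Y_D\,\nu(\E^X_DF)\ge\mathcal T'\nu(F)\ge\mathcal T'f_a .
\]
Take the $(-M)$-norm in $Y$ and apply the induction hypothesis:
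\[
\|\mathcal Tf\|_{-M}=\|\nu(\mathcal Tf)\|_{-M}\ge\|\mathcal T'f_a\|_{-M}\ge\|f_a\|_a=\|f\|_a .
\]

For \eqref{eq:tail}, let $t>0$. Since $f^a\ge f$, we have $\|f+t\|_a\ge(\E f)^{1/a}$. Markov's inequality for $(\mathcal T(f+t))^{-M}$ gives
\[
\PP[\mathcal Tf<\theta]\le\left(\frac{\theta+t}{(\E f)^{1/a}}\right)^M.
\]
Let $t\to0$.
\end{proof}

\subsection{Hitting a fixed clique}

We allow the target clique to lie inside a larger one, because this is needed in the planted model.

\begin{proposition}\label{prop:hit}
Adopt the assumptions of Theorem~\ref{thm:cover}. Fix sets $Q\subseteq P\subseteq[n]$ with $|Q|=q$, and let $G$ be $G(n,p)$ conditioned on $P$ being a clique. Define
\[
w_{Q,P}(G)=\PP\left[\A(G')=Q\mid G,\ U\cap P=Q\right].
\]
Then $\PP[w_{Q,P}(G)<\pi]\le\delta/(nZ_q)\le1/n$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of pairs not contained in $Q$, with independent Bernoulli$(p)$ coordinates. Let $f(x)$ be the probability that $\A$ returns $Q$ on the graph in which $Q$ is a clique and the other pairs are given by $x$.

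Because of the random relabeling, $\A$ returns each $q$-set with probability $\delta/\binom nq$ on $G(n,p)$. It returns $Q$ only when $Q$ is a clique. Hence $\E f=\delta/Z_q$, and in particular $\delta\le Z_q$.

Take $W=[n]\setminus Q$, with $\rho_v=0$ for $v\in P\setminus Q$ and $\rho_v=\rho$ for $v\notin P$. Then $w_{Q,P}(G)$ is the value of $\mathcal Tf$ at $G$. This function does not depend on the pairs that meet $P\setminus Q$. The other pairs of $\mathcal E$ are not contained in $P$, so the conditioning does not affect them. Thus $w_{Q,P}(G)$ has the law of $\mathcal Tf$ under the product measure.

Put $L=nZ_q/\delta\ge n$, so that $\pi=(\delta/Z_q)L^{-3\eta}$. Since $\E f\ge1/L$ and $\eta/(1-\eta)\le2\eta$,
\[
(\E f)^{1/a}=(\E f)(\E f)^{\eta/(1-\eta)}\ge(\delta/Z_q)L^{-2\eta}.
\]
Now \eqref{eq:tail} with $\theta=\pi$ bounds the probability in question by $(L^{-\eta})^{1/\eta}=1/L$.
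\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
If $Q$ is a clique of $G$, then $\PP[\A_\rho(G)=Q\mid G]=\rho^qw_{Q,Q}(G)$. By Proposition~\ref{prop:hit}, the expected number of $q$-cliques with $w_{Q,Q}(G)<\pi$ is at most $Z_q\cdot\delta/(nZ_q)\le1/n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sample}]
Here $\ln(nZ_q/\delta)=O(\log^2n)$, so $\pi=(1-o(1))\delta/Z_q$. Also $\rho^q\ge n^{-O(\log\log n)}$. By Lemma~\ref{lem:aux}(2), the graph has $(1+o(1))Z_q$ cliques of size $q$ w.h.p. Define
\[
t(G)=\frac{\PP[\A_\rho(G)\neq\bot\mid G]}{\rho^q\delta}.
\]
Theorem~\ref{thm:cover} gives $t(G)\ge1-o(1)$ w.h.p. For every value of $U$, the graph $G'$ has law $G(n,\frac12)$. So $G'$ is independent of $U$, and $\E\,t(G)=1$. Since $t\ge0$, it follows that $t(G)=1+o(1)$ w.h.p.

Conditioned on returning a clique, $\A_\rho$ therefore returns each of the $(1+o(1))Z_q$ cliques with probability at least $(1-o(1))/Z_q$. This gives the total variation bound.
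\end{proof}

\section{Proofs for the Planted Clique Results}\label{sec:planted}

\begin{proof}[Proof of Theorem \ref{thm:planted}]
Let $\rho_0=(\eta/2)^4$ and $\rho=\min\{\rho_0,q/k\}$. The algorithm $\B$ runs $\A_\rho$. If it obtains a clique $Q$, it outputs $Q$ together with all common neighbors of $Q$ in $G$.

Condition on $\PC=P$. Call a $q$-set $Q\subseteq P$ \emph{good} if $w_{Q,P}(G)\ge\pi$ and no vertex outside $P$ is adjacent to all of $Q$. By Proposition~\ref{prop:hit}, a given $Q$ fails to be good with probability at most $1/n+n2^{-q}$. By Markov's inequality, with probability at least $1-2/n-2n2^{-q}$, at least half of the $q$-subsets of $P$ are good. Fix such a graph.

If $Q$ is good, $U\cap P=Q$ and $\A(G')=Q$, then $\B$ outputs $P$. These events are disjoint for different $Q$, so
\[
\PP[\B(G)=P\mid G,P]\ge\frac12\binom kq\rho^q(1-\rho)^{k-q}\,\pi .
\]
We have $\binom kq\rho^q\ge(k\rho/q)^q\ge\rho_0^q$ and $(1-\rho)^k\ge e^{-2\rho k}\ge e^{-2q}$. Since $\rho_0/e^2\ge2(\eta/4)^4$, this proves \eqref{eq:planted}.

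For the second part take $\eta=1/\log n$. Then $(4/\eta)^{4q}=n^{O(\log\log n)}$ and $(nZ_q/\delta)^{3\eta}=n^{O(1)}$. Moreover
\[
Z_q\le n^q2^{-\binom q2}=n^{\left((1-\eps^2)/2+o(1)\right)\log n},
\]
and $n2^{-q}=o(1)$. Repeat $\B$ with fresh coins until its output is a clique of size $k$. By Lemma~\ref{lem:aux}(3), w.h.p.\ $\PC$ is the only such clique. By \eqref{eq:planted}, w.h.p.\ it appears within $n(4/\eta)^{4q}/\pi$ repetitions. This gives \eqref{eq:time}, and each repetition reuses the same space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:karp}]
(1) A polynomial-time finder uses polynomial space. If $\delta\ge n^{-c\log n}$ with $c<\eps^2/2$, then the exponent in \eqref{eq:time} is below $\frac12$. This contradicts Hypothesis~\ref{hyp}. A coloring with at most $(1-\eps)n/\log n$ colors has a class of size at least $(1+\eps)\log n$. That class is a clique of the complement graph, which also has law $G(n,\frac12)$.

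(2) This is immediate from \eqref{eq:time}.

(3) Let $q_0$ be the largest $j$ with $Z_j\ge1$. It is classical that $q_0=(2+o(1))\log n$ and that $\omega(G)\ge q_0-1$ w.h.p.\ \cite[Section 4.5]{AS16}. An algorithm of the stated kind thus gives a polynomial-time $q$-clique finder with $q=q_0-1-D$ and $\delta\ge\frac13$. For $j=(2+o(1))\log n$,
\[
\frac{Z_{j-1}}{Z_j}=\frac{j2^{j-1}}{n-j+1}=n^{1+o(1)}.
\]
Since $Z_{q_0+1}<1$, we get $Z_q\le n^{D+2+o(1)}$. With $\eta=\frac12$, the right side of \eqref{eq:planted} is at least $n^{-O(1)}$. Repeating $\B$ then recovers $\PC$ w.h.p.\ in polynomial time.
\end{proof}

\section{Proof of Theorem \ref{thm:sparse}}\label{sec:sparse}

In this section $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly in $n$ and $p$. We assume that $d$ is large and $\delta>0$. Let $q=\lceil(1+\eps)r\rceil$.

Since $p\le b\le2p$ and $b\le\ln2$, we have $r\ge\ln d$ and $r\ge n\ln d/(2d)$. The first bound gives $\ln n\le2r$ when $d\ge\sqrt n$, and the second gives it when $d<\sqrt n$. Hence
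\begin{equation}\label{eq:small}
\ln n\le2r,\qquad q\le3r=o(\Lambda),\qquad\frac{en}q\le\frac{2ed}{\ln d}\le d .
\end{equation}

We apply Theorem~\ref{thm:cover} to the complement graph, with $\eta=\xi/6$ and $\rho=(\eta/2)^4$. The quantity $Z_q$ is now the expected number of independent $q$-sets. By \eqref{eq:small} we have $\binom nq\le d^q$, so
\[
\ln Z_q\le q\ln d-b\binom q2=\left(1+\eps-\frac{(1+\eps)^2}2+o(1)\right)\Lambda=\left(\frac{1-\eps^2}2+o(1)\right)\Lambda .
\]

Next we show that a $q$-set has few possible extensions. Call a vertex outside a set $Q$ \emph{free} for $Q$ if it has no neighbor in $Q$. Let $m=\lceil2q/\eps\rceil$. Since $(1-p)^q\le d^{-1-\eps}$ and $en/m\le d$, the probability that some $q$-set has $m$ free vertices is at most
\[
\binom nq\binom nm(1-p)^{qm}\le d^{q}\,d^{m}\,d^{-(1+\eps)m}\le d^{-q}\le\frac1n .
\]

The algorithm $\B$ runs $\A_\rho$. If it obtains a set $Q$, it adds each free vertex independently with probability $\frac12$ and outputs the result. With probability at least $1-2/n$, the graph satisfies the conclusion of Theorem~\ref{thm:cover}, and every $q$-set has fewer than $m$ free vertices. Fix such a graph and an independent set $I$ with $|I|\ge q$. Choose a $q$-set $Q\subseteq I$. All vertices of $I\setminus Q$ are free for $Q$, so
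\[
\PP[\B(G)=I\mid G]\ge2^{-m}\rho^q\,n^{-\xi/2}\left(\frac\delta{Z_q}\right)^{1+\xi/2}.
\]
By \eqref{eq:small}, the product of the first three factors is $e^{-o(\Lambda)}$. The bound on $Z_q$ completes the proof. \qed

\section{Proof of Theorem \ref{thm:equiv}}\label{sec:equiv}

\begin{lemma}\label{lem:ineq}
For all $\eps\in(0,1)$ and $C>2$:
\begin{itemize}
\item[(a)] $\mu\le\frac12$ and $\sigma(C)\le\frac12$;
\item[(b)] $\max\{\mu,\sigma(C)\}\le\kappa(\eps)+(1-\eps^2)/2$;
\item[(c)] $\kappa(\eps)\le\eps^2\mu$;
\item[(d)] $\kappa(\eps)\le\frac12-\left(\frac12-\sigma(C)\right)\eps^2/(C-1)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Depth-first search lists all cliques in polynomial space, with polynomial time per clique. By Lemma~\ref{lem:aux}(1) and Markov's inequality, $G(n,\frac12)$ has at most $n^{(1/2+o(1))\log n}$ cliques w.h.p. Planting a clique of size $k=\lceil C\log n\rceil$ multiplies their number by at most $2^k=n^{O(1)}$. In the planted model, Lemma~\ref{lem:aux}(3) identifies $\PC$ in the list.

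(b) The bound on $\sigma(C)$ is \eqref{eq:time}. For $\mu$, apply Theorem~\ref{thm:sparse} to the complement graph, with $p=\frac12$ and arbitrarily small $\xi$. By Lemma~\ref{lem:aux}(2), a maximum clique has size at least $(1+\eps)r$ w.h.p. Repeat $\B$ a total of $n^{((1-\eps^2)/2+2\xi)\log n}$ times and keep the largest clique found. It is w.h.p.\ a maximum clique.

(c) Fix $\eps'\in(\eps,1)$ and split the vertices into two halves. In the first half, the greedy algorithm w.h.p.\ finds a clique $S$ of size $\lfloor(1-\eps')\log n\rfloor$ \cite{GM75}. The number $N$ of common neighbors of $S$ in the second half is binomial, and it is $\Theta(n^{\eps'})$ w.h.p. Given $N$, these vertices induce $G(N,\frac12)$, whose maximum clique has $(2-o(1))\eps'\log n$ vertices w.h.p. Find that clique and join it to $S$. The result has size $(1+\eps'-o(1))\log n$. So $\kappa(\eps)\le\eps'^2\mu$, and we let $\eps'\to\eps$.

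(d) Fix $\alpha>\sigma(C)$. Let $\mathcal R$ recover a planted clique of size $\lceil C\log N\rceil$ among $N$ vertices in time $N^{\alpha\log N}$, with probability at least a constant $c_0>0$. Put
\[
x=\frac{\eps}{C-1},\qquad N=\lceil n^x\rceil,\qquad k=\lceil C\log N\rceil,\qquad s=\lceil(1-x)\log n\rceil+2 .
\]
Then $q=s+k$ satisfies $(1+\eps)\log n\le q\le(1+\eps)\log n+O(1)$.

Consider the following $q$-clique finder. Enumerate the $s$-cliques $S$ of the input. Whenever $S$ has at most $N$ common neighbors, take the graph they induce and pad it to $N$ vertices, using new vertices with independent uniformly random edges. Relabel it at random and run $\mathcal R$. If $\mathcal R$ returns a $k$-clique consisting of original vertices, output its union with $S$.

First let the input be $G(n,\frac12,q)$, and fix an $s$-set $S\subseteq\PC$. Its common neighbors are the $k$ vertices of $\PC\setminus S$ and a binomial number of others, with mean at most $N/4$. So there are at most $N$ of them w.h.p. The identity of these vertices depends only on the edges at $S$. Hence the padded and relabeled graph has law $G(N,\frac12,k)$. The finder therefore succeeds with probability at least $c_0-o(1)$. By Lemma~\ref{lem:aux}(2), the same holds on $G(n,\frac12)$.

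In $G(n,\frac12)$, the expected number of cliques of size at most $s$ is at most
\[
(s+1)\,n^s2^{-\binom s2}=n^{((1-x^2)/2+o(1))\log n}.
\]
Stopping the enumeration after $n$ times this many cliques changes the success probability by at most $1/n$. Thus $\kappa(\eps)\le(1-x^2)/2+\alpha x^2$. Let $\alpha\to\sigma(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
The upper bounds follow from (a) and (c). Each of (1) and (3) implies (5), by (b). Clearly (5) implies (4), and (4) implies (3) by (c). If (5) holds, letting $\eps\to1$ in (d) gives $\sigma(C)\ge\frac12$, which is (2). Finally, (2) implies (1).

Now use the polynomial-space convention. Statement (2) implies Hypothesis~\ref{hyp} by definition. If (5) fails, then $\kappa(\eps)<\eps^2/2$ for some $\eps$, and \eqref{eq:time} refutes Hypothesis~\ref{hyp}.
\end{proof}

\section{Proof of Theorem \ref{thm:dense}}\label{sec:dense}

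We turn the given algorithm $\A$ into a $K$-clique finder with a very small success probability, which Theorem~\ref{thm:planted} allows. Let $\delta_0$ be the success probability of $\A$. Let $\mathcal H$ be the set of graphs on $[K]$ with at least $\gamma\binom K2$ edges, so that $|\mathcal H|\le2^{h(\gamma)\binom K2}$. The \emph{pattern} of a successful run of $\A$ is the graph induced on its output, with the vertices labeled $1,\dots,K$ in increasing order. It belongs to $\mathcal H$.

On input $G$, the finder does the following.
\begin{enumerate}
\item Run $\A$ on a fresh sample of $G(n,\frac12)$. If it fails, return $\bot$. Otherwise let $H$ be the pattern.
\item Choose a uniformly random map $\varphi:[n]\to[K]$. Obtain $G^*$ from $G$ by flipping each pair $\{u,v\}$ for which $\varphi(u)\ne\varphi(v)$ and $\{\varphi(u),\varphi(v)\}$ is not an edge of $H$.
\item Run $\A$ on $G^*$, and return its output if that is a $K$-clique of $G$. Otherwise return $\bot$.
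\end{enumerate}

If $G\sim G(n,\frac12)$, then $G^*$ has law $G(n,\frac12)$ and is independent of $(H,\varphi)$. By the Cauchy--Schwarz inequality, both runs succeed with the same pattern with probability at least $\delta_0^2/|\mathcal H|$. Given this, with probability $K^{-K}$ the map $\varphi$ sends the $i$-th vertex of the second output to $i$, for every $i$. In that case the flipped pairs inside the output are exactly its non-edges in $G^*$. So the output is a clique of $G$.

The finder therefore has success probability $\delta\ge\delta_0^2K^{-K}/|\mathcal H|$, and
\[
\frac{Z_K}\delta\le\delta_0^{-2}K^Kn^K2^{-(1-h(\gamma))\binom K2}=n^{(z(x,\gamma)+o(1))\log n}.
\]
Apply \eqref{eq:planted} with $q=K$ and $\eta=1/\log n$. Here $n2^{-K}=o(1)$ because $x>1$. Repeating $\B$, as in the proof of Theorem~\ref{thm:planted}, gives the stated running time.

If $T$ is polynomial and $z(x,\gamma)<\frac12$, this shows that $\sigma(C)<\frac12$ in polynomial space for $C=\max\{x,3\}$. By Theorem~\ref{thm:equiv}, that contradicts Hypothesis~\ref{hyp}. \qed

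\section{Conclusion and future directions}

We have shown that the greedy threshold for cliques and independent sets in random graphs is a barrier for all polynomial-time algorithms, unless exhaustive search can be improved by a constant factor in the exponent. For cliques in $G(n,\frac12)$, one statement about the planted problem is equivalent to the whole complexity curve $\kappa(\eps)=\eps^2/2$. Several questions remain.

\begin{itemize}
\item[(1)] Does Karp's conjecture follow from a planted clique assumption without an exact exponent? Theorem~\ref{thm:equiv} shows that the exact exponent is needed for the sharp running time. It does not show that it is needed for a superpolynomial lower bound.

\item[(2)] Theorem~\ref{thm:dense} covers $K=\Theta(\log n)$, and we do not claim that its threshold is sharp for $\gamma<1$. Is there a sharp version for the densest $K$-subgraph problem with $K=n^\alpha$, studied in \cite{GZ19,EG22}? There the algorithm may also choose the edge pattern inside its solution, and resampling vertices does not randomize that choice.

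\item[(3)] Can the factor $n^{O(\log\log n)}$ in Corollary~\ref{cor:sample} be made polynomial?
\end{itemize}

\begin{thebibliography}{BBSV19}

\bibitem[AKS98]{AKS98} N.~Alon, M.~Krivelevich and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms}, 13:457--466, 1998.

\bibitem[AS16]{AS16} N.~Alon and J.~Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem[BBH18]{BBH18} M.~Brennan, G.~Bresler and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.

\bibitem[BBSV19]{BBSV19} P.~Balister, B.~Bollob\'as, J.~Sahasrabudhe and A.~Veremyev. Dense subgraphs in random graphs. \emph{Discrete Applied Mathematics}, 260, 2019.

\bibitem[Bor82]{Bor82} C.~Borell. Positivity improving operators and hypercontractivity. \emph{Mathematische Zeitschrift}, 180, 1982.

\bibitem[BR13]{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.

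\bibitem[CMZ23]{CMZ23} Z.~Chen, E.~Mossel and I.~Zadik. Almost-linear planted cliques elude the Metropolis process. \emph{SODA}, 2023.

\bibitem[COE15]{COE15} A.~Coja-Oghlan and C.~Efthymiou. On independent sets in random graphs. \emph{Random Structures \& Algorithms}, 47:436--486, 2015.

\bibitem[DKK21]{DKK21} I.~Dinur, N.~Keller and O.~Klein. Fine-grained cryptanalysis: tight conditional bounds for dense $k$-SUM and $k$-XOR. \emph{FOCS}, 2021.

\bibitem[EG22]{EG22} H.~El Cheairi and D.~Gamarnik. Densest subgraphs of a dense Erd\H{o}s--R\'enyi graph. Asymptotics, landscape and universality. arXiv:2212.03925, 2022.

\bibitem[Fis26]{Fis26} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem[GJW20]{GJW20} D.~Gamarnik, A.~Jagannath and A.~S.~Wein. Low-degree hardness of random optimization problems. \emph{FOCS}, 2020.

\bibitem[GKW25]{GKW25} D.~Gamarnik, E.~C.~K{\i}z{\i}lda\u{g} and L.~Warnke. Optimal hardness of online algorithms for large independent sets. Preprint, 2025.

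\bibitem[GM75]{GM75} G.~Grimmett and C.~McDiarmid. On colouring random graphs. \emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 77, 1975.

\bibitem[GS17]{GS17} D.~Gamarnik and M.~Sudan. Limits of local algorithms over sparse random graphs. \emph{Annals of Probability}, 45, 2017.

\bibitem[GZ19]{GZ19} D.~Gamarnik and I.~Zadik. The landscape of the planted clique problem: dense subgraphs and the overlap gap property. arXiv:1904.07174, 2019.

\bibitem[HS23]{HS23} S.~Hirahara and N.~Shimizu. Hardness self-amplification: simplified, optimized, and unified. \emph{STOC}, 2023.

\bibitem[HS24]{HS24} S.~Hirahara and N.~Shimizu. Planted clique conjectures are equivalent. \emph{STOC}, 2024.

\bibitem[Jer92]{Jer92} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 3:347--360, 1992.

\bibitem[JP00]{JP00} A.~Juels and M.~Peinado. Hiding cliques for cryptographic security. \emph{Designs, Codes and Cryptography}, 20, 2000.

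\bibitem[Kar76]{Kar76} R.~M.~Karp. The probabilistic analysis of some combinatorial search algorithms. In \emph{Algorithms and Complexity: New Directions and Recent Results}. Academic Press, 1976.

\bibitem[KM26]{KM26} D.~Kunisky and S.~Mao. Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques. arXiv:2609.24780, 2026.

\bibitem[LPPV26]{LPPV26} T.~Le, A.~Pavan, X.~P\'erez-Gim\'enez and N.~V.~Vinodchandran. Cliques, quasi-cliques, and bicliques in random graphs: sampling and algorithms. arXiv:2611.28307, 2026.

\bibitem[LS24]{LS24} S.~Li and T.~Schramm. Some easy optimization problems have the overlap-gap property. arXiv:2411.01836, 2024.

\bibitem[MOS13]{MOS13} E.~Mossel, K.~Oleszkiewicz and A.~Sen. On reverse hypercontractivity. \emph{Geometric and Functional Analysis}, 23, 2013.

\bibitem[MRS21]{MRS21} P.~Manurangsi, A.~Rubinstein and T.~Schramm. The strongish planted clique hypothesis and its consequences. \emph{ITCS}, 2021.

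\bibitem[NR25]{NR25} A.~Nagda and P.~Raghavendra. On optimal distinguishers for planted clique. arXiv:2505.01990, 2025.

\bibitem[PP10]{PP10} R.~Paturi and P.~Pudl\'ak. On the complexity of circuit satisfiability. \emph{STOC}, 2010.

\bibitem[Ros08]{Ros08} B.~Rossman. On the constant-depth complexity of $k$-clique. \emph{STOC}, 2008.

\bibitem[RV17]{RV17} M.~Rahman and B.~Vir\'ag. Local algorithms for independent sets are half-optimal. \emph{Annals of Probability}, 45, 2017.

\bibitem[Wei22]{Wei22} A.~S.~Wein. Optimal low-degree hardness of maximum independent set. \emph{Mathematical Statistics and Learning}, 4, 2022.

\end{thebibliography}

\appendix
\section{Auxiliary lemma}

The following estimates are standard. The comparison in part (2) is in the spirit of \cite{JP00}.

\begin{lemma}\label{lem:aux}
Fix $c>0$.
\begin{itemize}
\item[(1)] For $p\le\frac12$, the expected number of independent sets in $G(n,p)$ is at most $e^{(1/2+o(1))\Lambda}$ as $d=np\to\infty$.
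\item[(2)] If $q\le(2-c)\log n$, then w.h.p.\ $G(n,\frac12)$ has $(1+o(1))Z_q$ cliques of size $q$. The total variation distance between $G(n,\frac12)$ and $G(n,\frac12,q)$ is $o(1)$.
\item[(3)] If $k\ge(2+c)\log n$, then w.h.p.\ $\PC$ is the only $k$-clique of $G(n,\frac12,k)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We have $\binom nj\le d^jp^{-j}/j!\le d^je^{1/p}$. Also
\[
j\ln d-b\binom j2\le\frac{(\ln d+b/2)^2}{2b}=\left(\frac12+o(1)\right)\Lambda .
\]
Sum over the $n+1$ values of $j$. Use $1/p\le2/b=o(\Lambda)$, and $\ln(n+1)=o(\Lambda)$ from \eqref{eq:small}.

(2) Let $X$ be the number of $q$-cliques. Two independent uniform $q$-sets share exactly $j$ vertices with probability at most $(q^2/n)^j$. Hence
\[
\frac{\E X^2}{Z_q^2}\le1+\sum_{j=1}^q\left(\frac{q^2}n\right)^j2^{\binom j2}\le1+\sum_{j\ge1}\left(\frac{q^22^{q/2}}n\right)^j=1+o(1).
\]
So $X/Z_q\to1$ in $L^2$. Both claims follow, because $X/Z_q$ is the density of $G(n,\frac12,q)$ with respect to $G(n,\frac12)$.

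(3) A $k$-set with $j\ge1$ vertices outside $\PC$ contains $j(k-j)+\binom j2\ge j(k-1)/2$ pairs that are not inside $\PC$. The expected number of $k$-cliques other than $\PC$ is therefore at most
\[
\sum_{j\ge1}\left(kn\,2^{-(k-1)/2}\right)^j=o(1).\qedhere
\]
\end{proof}

\end{document}
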